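# Freidlin–Wentzell theory without noise for networks of expanding maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of large deterministic networks of coupled circle maps, assuming uniform expansion but not weak coupling. The networks may be dense or sparse, and need only converge to a graphon in cut norm. Every attractor of the limiting self-consistent transfer operator is metastable for a time exponential in the number of nodes. We identify the exponent as a minimal relative entropy. When the operator has finitely many limit sets, the SRB measures satisfy a full large deviation principle, and a tree formula determines which phases they select. We also prove the conjectured limit of the SRB measures in the bistable model of Bardet, Keller and Zweimüller.

## 1. Introduction

A self-consistent transfer operator (STO) describes $N$ coupled maps in the limit $N\to\infty$ at fixed time. One wants to use it to predict what a large finite network does at long times. Beyond weak coupling the two limits conflict: a finite smooth expanding network has exactly one SRB measure, while its STO can have several attractors. How long does the network stay near each attractor? Which ones does the SRB measure select? Can it charge unstable states?

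The best previous results that I know are the following.

* **Graph limits.** Maquera, Pereira and Tanzi [MPT] defined the STO on a graphon. They proved convergence over one time step and, for small coupling, the existence of a stable fixed point. Sclosa and Tanzi [ST] proved finite-time convergence for much more general graph limits, and a uniform-in-time criterion for synchronization.
* **Long times.** Ekstroem, Tanzi and Tenaglia [ETT] proved uniform-in-time propagation of chaos, with rate $\log N/N$, for strong expansion and small coupling. Tenaglia and Tanzi [TT] treat maps with added noise.
* **Several phases.** Multistable STOs were constructed by Bardet, Keller and Zweimüller [BKZ] and by Bahsoun and Liverani [BL]. Limits of the SRB measures are known to be invariant under the STO and carried by absolutely continuous states [K1, BKZ]. In the model of [BKZ], the unstable fixed point was excluded from the limit only after adding noise. Keller [K2] records the expected noiseless statement and proves large deviations at finite times.

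For systems with noise, these questions are the subject of Freidlin–Wentzell theory [FW, DG], which Hamm [H] applied to noisy coupled maps. Here we establish that theory without noise. The cost of a transition is the least relative entropy that must be hidden in the fine structure of a state for the STO itself to carry out the transition.

The Markov property is replaced by two facts. Every limiting rate function is the entropy plus a Lipschitz function (Lemma 5), and states of finite entropy relax to regular ones (Lemma 6). We then identify the rate function by balancing fluxes, an idea used for stochastic systems by Puhalskii [P].

## 2. Setting and results

### Networks and their limit

Let $\mathbb T=\mathbb R/\mathbb Z$, $f\in C^2(\mathbb T,\mathbb T)$ and $h\in C^2(\mathbb T^2,\mathbb R)$. A *network* is a real $N\times N$ matrix $w$ such that all row and column sums of $(|w_{ij}|)$ are at most $1$. It defines $F:\mathbb T^N\to\mathbb T^N$ by
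$$F_i(x)=f(x_i)+\sum_j w_{ij}\,h(x_i,x_j)\pmod 1 .$$
The model of [MPT] has $w=A/N$ for an adjacency matrix $A$, with the coupling strength absorbed into $h$.

Fix a measurable $W:[0,1]^2\to\mathbb R$ with $\int|W(z,z')|\,dz'\le1$ for all $z$. Put $W_w(z,z')=Nw_{\lceil Nz\rceil,\lceil Nz'\rceil}$. We use the cut norm in the equivalent form
$$\|U\|_\square=\sup_{|\varphi|\le1}\int\Big|\int U(z,z')\varphi(z')\,dz'\Big|\,dz .$$
A sequence of networks *converges to $W$* if $N\to\infty$ and $\|W_w-W\|_\square\to0$. This covers convergent dense graphs. It also covers sparse regular graphs, normalized by their degree, whose nontrivial normalized eigenvalues tend to $0$; then $W\equiv1$.

A *profile* is a probability measure $\nu=dz\otimes\nu_z$ on $[0,1]\times\mathbb T$ with first marginal Lebesgue. The profiles form a compact metric space $(\mathcal P,d)$, where $d$ is the $1$-Wasserstein distance. Topological terms refer to $d$. The STO of [MPT] is
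$$(\mathcal F\nu)_z=(g_{\nu,z})_*\nu_z,\qquad g_{\nu,z}(x)=f(x)+\int W(z,z')h(x,y)\,\nu(dz',dy).$$
The empirical profile of $x\in\mathbb T^N$ is $L(x)=dz\otimes\delta_{x_{\lceil Nz\rceil}}$. Write $L_t=L(F^tx)$. Probabilities $\mathbb P$ refer only to the choice of the initial point $x$.

### The expansion hypothesis

We assume that there are $\sigma>1$ and $C_0$, common to all networks considered, such that
$$\min|f'|-\|\partial_1h\|_\infty\ge\sigma,\tag{E1}$$
$$|DF^t(x)v|_1\ge C_0^{-1}\sigma^t|v|_1\qquad\text{for all }t,x,v.\tag{E2}$$
Both hold for every network if $\min|f'|-\|\partial_1h\|_\infty-\|\partial_2h\|_\infty>1$. For dense networks, any $\ell^p$ norm may be used in (E2); see Lemma 1. Section 9 shows that multistability occurs under these hypotheses.

By (E2), $F$ has a unique absolutely continuous invariant probability measure $\mu_N$, its SRB measure [KS].

Call a measure on $\mathbb T^n$ *$b$-regular* if it has a positive density whose logarithm is $b$-Lipschitz for the $\ell^1$ distance. Products of $b$-regular measures are $b$-regular. Let $\mathcal R$ be the set of profiles whose fibres $\nu_z$ are almost all $a$-regular, where $a$ is a large constant fixed in Section 3. The set $\mathcal R$ is compact and $\mathcal F\mathcal R\subset\mathcal R$.

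A *limit set* is the $\omega$-limit set of a point of $\mathcal R$. An *attractor* is a nonempty compact set $\mathcal A\subset\mathcal R$ with $\mathcal F\mathcal A\subset\mathcal A$ that uniformly attracts $\{\nu\in\mathcal R:d(\nu,\mathcal A)\le r_0\}$ for some $r_0>0$. Its *basin* is the relatively open set of $\nu\in\mathcal R$ with $d(\mathcal F^t\nu,\mathcal A)\to0$. Thus stability is assumed only among regular densities, whereas the $L_t$ are atomic on every fibre.

### The quasipotential

Let $H(\eta|\kappa)$ denote relative entropy, and put $H(\eta)=H(\eta|\mathrm{Leb})$. An *approach* from a limit set $K$ to $\nu\in\mathcal P$ is a sequence $(\eta_n,\kappa_n,t_n)$ with
$$\eta_n\in\mathcal P,\quad\kappa_n\in K,\quad t_n\ge0,\qquad d(\eta_n,\kappa_n)\to0,\qquad\mathcal F^{t_n}\eta_n\to\nu .$$
Its cost is $\liminf H(\eta_n|\kappa_n)$. Let $V_K(\nu)$ be the infimum of these costs. By a diagonal argument, $V_K$ is lower semicontinuous and the infimum is attained when finite. It depends only on the STO.

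### Results

**Theorem 1 (large deviations and phase selection).** *Let the networks converge to $W$. Suppose that $K_1,\dots,K_m$ are disjoint limit sets and that every orbit in $\mathcal R$ has an accumulation point in their union. Put $V_{ij}=\min_{K_j}V_{K_i}$, which is finite, and*
$$e_i=\min_{\mathcal T}\sum_{(j\to k)\in\mathcal T}V_{jk},\qquad \ell_i=e_i-\min_je_j,$$
*where $\mathcal T$ runs over the spanning trees of $\{1,\dots,m\}$ directed towards $i$. Then the law of $L$ under $\mu_N$ satisfies the large deviation principle on $\mathcal P$, with speed $N$ and rate function*
$$I(\nu)=\min_i\big(\ell_i+V_{K_i}(\nu)\big).$$

The hypothesis on the $K_i$ is the analogue of the usual one in [FW, Ch. 6]. They may be fixed points, periodic orbits or chaotic sets, stable or unstable.

**Theorem 2 (Arrhenius law).** *Let the networks converge to $W$. Let $K$ be a limit set and $O\supset K$ an open set with $\overline O\ne\mathcal P$. Suppose that every orbit contained in $\mathcal R\cap\overline O$ has an accumulation point in $K$. Take $b$-regular initial laws, for any fixed $b$, such that $L_0$ converges in probability to a profile whose orbit stays in $O$. Put*
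$$\tau=\min\{t:L_t\notin O\},\qquad V^-=\inf_{\mathcal P\setminus O}V_K,\qquad V^+=\inf_{\mathcal P\setminus\overline O}V_K .$$
*Then $V^+<\infty$ and, for every $\varepsilon>0$,*
$$\mathbb P\big(V^--\varepsilon\le N^{-1}\log\tau\le V^++\varepsilon\big)\to1 .$$
*If $K$ is an attractor and $O=\{d(\cdot,K)<r\}$, then $V^-=V^+>0$ for all small $r$ outside a countable set.*

In the setting of Theorem 1, take $O=\{d(\cdot,\bigcup_{j\ne i}K_j)>r\}$. By lower semicontinuity, both exponents for leaving phase $i$ then tend to $\min_{j\ne i}V_{ij}$ as $r\to0$.

The next theorem needs no hypothesis on the limit sets.

**Theorem 3 (metastability).** *Let $\mathcal A$ be an attractor, $\nu$ a point of its basin, $b\ge0$ and $\varepsilon>0$. Put $\Lambda=\bigcap_t\mathcal F^t\mathcal R$. There are $\delta,c,T>0$ such that the following hold for every sufficiently large network with $\|W_w-W\|_\square<\delta$ and every $b$-regular initial law.*

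*(a) $\mathbb P(d(L_t,\Lambda)>\varepsilon)\le e^{-cN}$ for all $t\ge T$.*

*(b) $\mathbb P\big(d(L_0,\nu)<\delta\text{ and }d(L_t,\mathcal A)>\varepsilon\text{ for some }t\in[T,e^{cN}]\big)\le e^{-cN}$.*

*Moreover, along any sequence of networks converging to $W$:*

*(c) Every point of the boundary in $\mathcal R$ of the basin has a neighbourhood $U$ for which $\mu_N(L\in U)$ is exponentially small in $N$.*

If $\Lambda$ is a single point, (a) makes the mean-field limit uniform in time. Parts (a) and (b) need only a fixed small cut distance, so they also apply to good expanders of large bounded degree.

**Theorem 4.** *In the bistable regime of the noiseless model of [BKZ], the law of the empirical measure under $\mu_N$ converges to $\frac12\delta_{u_-}+\frac12\delta_{u_+}$, where $u_\pm$ are the two stable fixed points. A neighbourhood of the unstable fixed point has exponentially small mass.*

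This is the statement expected in [K2, after Theorem C]. The model is recalled in Section 8.

We do not treat couplings strong enough to destroy (E2), and we do not recover the polynomial error rates of [ETT].

## 3. Regularity and continuity

Throughout, $C$ denotes constants independent of $N$ and of time.

**Lemma 1.** *Assume (E1). Then (E2) holds, possibly with a smaller $\sigma>1$, in each of these cases:*

*(i) $\min|f'|-\|\partial_1h\|_\infty-\|\partial_2h\|_\infty>1$.*

*(ii) $|w_{ij}|\le C/N$, and (E2) holds with $\ell^1$ replaced by $\ell^p$ for some $p\in[1,\infty]$.*

*Proof.* Write $DF=\Delta+E$, where $E_{ij}=w_{ij}\partial_2h(x_i,x_j)$ and $\Delta$ is diagonal with $|\Delta_{ii}|\ge\min|f'|-\|\partial_1h\|_\infty$. Since $\|E\|_{1\to1}\le\|\partial_2h\|_\infty$, case (i) follows.

For (ii), put $M_s=DF(F^sx)^{-1}$. From $M_s-\Delta_s^{-1}=-M_sE_s\Delta_s^{-1}$ we get
$$M_0\cdots M_{t-1}=\Delta_0^{-1}\cdots\Delta_{t-1}^{-1}-\sum_{s<t}M_0\cdots M_s\,E_s\,\Delta_s^{-1}\cdots\Delta_{t-1}^{-1}.$$
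We have $\|E_s\|_{1\to p}\le CN^{1/p-1}$ and $|v|_1\le N^{1-1/p}|v|_p$. So the product has $\ell^1$ operator norm at most $(1+Ct)\sigma^{-t}$. ∎

**Lemma 2.** *There is $a_0$, independent of the network, with the following property. Let $k:\mathbb T^N\to\mathbb R$ be $1$-Lipschitz for the $\ell^1$ distance, and put $Qm=F_*(e^{-k}m)$. If $m$ is $b$-regular, then $Q^tm$ is $(C_0\sigma^{-t}b+a_0)$-regular.*

*Proof.* The entries of $DF^{-1}$ are bounded by $C_0$. The bounds on the row and column sums of $w$ give $\sum_{i,j}|\partial_l\partial_jF_i|\le C$ for each $l$. Hence
$$\big|\partial_l\log|\det DF|\big|=|\operatorname{tr}(DF^{-1}\partial_lDF)|\le C.$$
If $m$ has density $\rho$, then $Q^tm$ has density
$$x\mapsto\sum_{F^ty=x}\rho(y)\prod_{s<t}\frac{e^{-k(F^sy)}}{|\det DF(F^sy)|}.$$
Along each local inverse branch, $x\mapsto F^sy$ is $C_0\sigma^{s-t}$-Lipschitz. So the logarithm of each term has Lipschitz constant at most $C_0\sigma^{-t}b+(1+C)C_0/(\sigma-1)$. Such a bound is preserved under sums of positive functions. ∎

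Taking $k=0$ and Cesàro limits of $F^t_*\mathrm{Leb}$ shows that $\mu_N$ is $a_0$-regular.

The fibre maps satisfy $|g'|\ge\sigma$ and $|g''|\le B_0:=\|f''\|_\infty+\|\partial_1^2h\|_\infty$. Fix
$$a>\max\{a_0+1,\;B_0/(\sigma-1)\}.$$
For $b\ge a$, each fibre map sends $b$-regular probability densities to $b'$-regular ones, where $b'=(b+B_0)/\sigma<b$. In particular $\mathcal F\mathcal R\subset\mathcal R$.

The $a$-regular probability measures on $\mathbb T$ form a compact convex set. It is cut out by countably many inequalities $\int\varphi_n\,dm\le c_n$ with $\varphi_n$ continuous. Requiring these for almost every $z$ is a closed condition in $\mathcal P$, so $\mathcal R$ is compact.

If $p$ is a $b'$-regular probability density, then $p-e^{-b'}(1-b'/b)$ is $b$-regular. Thus a fixed fraction of any two $b$-regular probability densities can be cancelled at each step. Taking $b=a+2$ gives the classical loss of memory: there is $\theta<1$ with
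$$\|(g_t\circ\dots\circ g_1)_*(p-q)\|_{L^1}\le2\theta^t\tag{1}$$
for all fibre maps $g_s$ and all $(a+2)$-regular probability densities $p,q$.

**Lemma 3.** *For each $\gamma>0$ there are $C,c>0$ such that every $a$-regular probability measure $m$ on $\mathbb T^N$ satisfies $m(d(L,\mathcal R)\ge\gamma)\le Ce^{-cN}$.*

*Proof.* The conditional law $p_i$ of $x_i$ given $x_1,\dots,x_{i-1}$ is $a$-regular. So the random profile $\Pi=dz\otimes p_{\lceil Nz\rceil}$ lies in $\mathcal R$. For a fixed $1$-Lipschitz $\varphi$, the quantity $N\int\varphi\,d(L-\Pi)$ is a sum of $N$ martingale differences bounded by $1/2$. Apply Azuma's inequality to each member of a finite $\gamma/4$-net of the $1$-Lipschitz functions modulo constants. ∎

We also use the stronger metric
$$\bar d(\eta,\nu)=\int d_{\mathbb T}(\eta_z,\nu_z)\,dz\ \ge\ d(\eta,\nu),$$
where $d_{\mathbb T}$ is the Wasserstein distance on $\mathbb T$. Write $\eta_t=\mathcal F^t\eta$ when the subscript denotes time, and put
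$$G_\eta^t(z,x)=\big(z,\;g_{\eta_{t-1},z}\circ\dots\circ g_{\eta_0,z}(x)\big).$$
Then $\eta_t=(G^t_\eta)_*\eta$ and $(G^t_\eta)_*\mathcal R\subset\mathcal R$.

**Lemma 4.** *The map $\mathcal F$ is continuous. For each fixed $t$,*
$$\sup_{\rho\in\mathcal P}\bar d\big((G^t_\eta)_*\rho,(G^t_\kappa)_*\rho\big)\to0\quad\text{uniformly as }d(\eta,\kappa)\to0,\tag{2}$$
$$\sup_xd\big(L(F^tx),\mathcal F^tL(x)\big)\to0\quad\text{as }\|W_w-W\|_\square\to0 .\tag{3}$$

*Proof.* All profiles have the same first marginal, and continuous functions are dense in $L^1([0,1];C(\mathbb T))$. So $\nu\mapsto\int\varphi\,d\nu$ is continuous for every $\varphi$ in that space.

Let $\nu^n\to\nu$. Then $g_{\nu^n,z}(x)\to g_{\nu,z}(x)$ for all $z,x$. Equicontinuity in $x$ and dominated convergence give $\int\sup_x|g_{\nu^n,z}-g_{\nu,z}|\,dz\to0$. Therefore, for Lipschitz $\varphi$,
$$\int\varphi\,d\mathcal F\nu^n=\int\varphi\circ G^1_\nu\,d\nu^n+o(1)\to\int\varphi\,d\mathcal F\nu .$$
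This proves continuity. It also gives (2), because $\mathcal P$ is compact and the fibre maps are uniformly Lipschitz.

For (3), put $E(z,u)=\int(W_w-W)(z,z')h(u,y)\,L(x)(dz',dy)$. Since $\sup_u|E|\le\int(|E|+|\partial_uE|)\,du$,
$$d(L(Fx),\mathcal FL(x))\le\int\sup_u|E(z,u)|\,dz\le(\|h\|_\infty+\|\partial_1h\|_\infty)\|W_w-W\|_\square .$$
Now iterate, using the uniform continuity of $\mathcal F$. ∎

## 4. Entropy and rate functions

Say that measures $m_N$ on $\mathbb T^N$ *have rate $I$* if $L_*m_N$ satisfies the large deviation principle with speed $N$ and lower semicontinuous rate function $I$. We use three standard facts.

* Lebesgue measure has rate $H$. This form of Sanov's theorem follows from [DZ, Cor. 4.6.14], since the limiting logarithmic moment generating function is $\varphi\mapsto\int\log\int e^{\varphi(z,x)}dx\,dz$.
* Since $\mathcal P$ is compact, every sequence of probability measures has a subsequence with a rate [DZ, Lemma 4.1.23].
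* Let the networks converge to $W$, let $m_N$ have rate $I$, and define $Q$ by $k=Nk_0\circ L$ with $k_0\ge0$ continuous. By (3), Varadhan's lemma and the contraction principle, $Q^tm_N$ has rate
$$I_t(\nu)=\min\Big\{I(\eta)+\sum_{s<t}k_0(\eta_s):\ \eta_t=\nu\Big\}.\tag{4}$$

For $\kappa\in\mathcal R$ we have $|\log\kappa|\le a$, so $|H(\eta|\kappa)-H(\eta)|\le a$. Relative entropy does not increase under push-forward. Comparing $\eta_t$ with $(G^t_\eta)_*\mathrm{Leb}\in\mathcal R$ therefore gives
$$H(\eta_t)\le H(\eta)+a\qquad(t\ge0).\tag{5}$$

**Lemma 5 (structure of rate functions).** *Let $b$-regular probability measures $m_N$ have rate $I$. Then $H-b\le I\le H+b$, and $I-H$ is $b$-Lipschitz for $\bar d$ on $\{H<\infty\}$. Consequently,*
$$|I(\eta)-I(\kappa)-H(\eta|\kappa)|\le(a+b)\,\bar d(\eta,\kappa)\qquad(\kappa\in\mathcal R,\ H(\eta)<\infty).\tag{6}$$

*Proof.* The density of $m_N$ lies between $e^{-bN}$ and $e^{bN}$, which gives the first claim. Put $u=I-H$ on $\{H<\infty\}$.

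*Step 1: a change of variables.* Let $S(z,x)=(z,S_zx)$, where the $S_z$ are orientation-preserving $C^1$ diffeomorphisms of $\mathbb T$, constant in $z$ on finitely many intervals. Define $\hat S(x)_i=S_{i/N}x_i$. Then $d(L(\hat Sx),S_*L(x))=O(1/N)$.

Put $\chi(z,x)=b|S_zx-x|-\log S_z'(x)$. Regularity and a change of variables give, for every Borel set $Y\subset\mathbb T^N$,
$$m_N(\hat SY)\ge\int_Y\exp\Big(-N\int\chi\,dL(x)-O(1)\Big)\,dm_N(x).$$
Both $S_*$ and $\eta\mapsto\int\chi\,d\eta$ are continuous on $\mathcal P$. Take $Y=\{L\in U\}$ and let $U$ shrink to $\eta$. This gives $I(S_*\eta)\le I(\eta)+\int\chi\,d\eta$. Since $H(S_*\eta)=H(\eta)-\int\log S_z'\,d\eta$, we obtain
$$u(S_*\eta)\le u(\eta)+b\int|S_zx-x|\,d\eta .\tag{7}$$

*Step 2: simple profiles.* Call a profile *simple* if its density is positive, continuous in $x$, and constant in $z$ on finitely many intervals. For simple $p,q$ there is a map $S$ as above with $S_*p=q$ and $\int|S_zx-x|\,dp=\bar d(p,q)$.

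Indeed, let $\Phi$ be a primitive of $p_z-q_z$. Kantorovich duality gives $d_{\mathbb T}(p_z,q_z)=\min_c\int|\Phi-c|$. The minimum is attained at some value $c=\Phi(x_0)$. Cut the circle at $x_0$ and take the increasing rearrangement.

If $H(\eta)<\infty$, there are simple $p^n$ with $H(\eta|p^n)\to0$. To see this, take near-maximizers in the variational formula
$$H(\eta)=\sup_\varphi\Big(\int\varphi\,d\eta-\log\iint e^\varphi\Big)$$
that are continuous in $x$ and piecewise constant in $z$. Normalize $e^\varphi$ on each fibre and apply Jensen's inequality.

*Step 3: approximation.* Fix a simple $q$. Let $S^n$ transport $p^n$ to $q$ as in Step 2, and put $\eta^n=S^n_*\eta$. Then $H(\eta^n|q)=H(\eta|p^n)\to0$. By Pinsker's inequality, $\eta^n\to q$ and $p^n\to\eta$ in total variation. Hence
$$H(\eta^n)\to H(q),\qquad \int|S^n_zx-x|\,d\eta\to\bar d(\eta,q).$$
By (7) and the lower semicontinuity of $I$,
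$$I(q)\le H(q)+u(\eta)+b\,\bar d(\eta,q).$$

Every $\eta'$ of finite entropy is an $L^1$ limit of simple profiles of entropy at most $H(\eta')$: average in $z$ over dyadic intervals and convolve in $x$ with the Poisson kernel. Lower semicontinuity now gives $u(\eta')\le u(\eta)+b\,\bar d(\eta,\eta')$.

Finally, (6) follows from $H(\eta|\kappa)=H(\eta)-H(\kappa)-\int\log\kappa\,d(\eta-\kappa)$, because $\log\kappa$ is $a$-Lipschitz on fibres. ∎

For $\eta,\kappa\in\mathcal R$ we have
$$H(\eta|\kappa)\le H(\eta|\kappa)+H(\kappa|\eta)=\int\log(\eta/\kappa)\,d(\eta-\kappa)\le2a\,\bar d(\eta,\kappa).$$
So any function satisfying (6) is $(3a+b)$-Lipschitz on $(\mathcal R,\bar d)$.

**Lemma 6 (relaxation).** *For each $M$, uniformly over $\kappa\in\mathcal R$ and $H(\eta)\le M$,*
$$\frac1T\sum_{t<T}\bar d\big(\eta_t,(G^t_\eta)_*\kappa\big)\to0\qquad(T\to\infty).$$

*Proof.* Put $\rho_t=(G_\eta^t)_*\kappa\in\mathcal R$. Choose measurable functions $\varphi_t(z,x)$, $1$-Lipschitz in $x$ and of zero $\rho_t$-mean on each fibre, such that
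$$\int\varphi_t\,d\eta_t\ge\bar d(\eta_t,\rho_t)-1/T.$$
This can be done by selecting from a countable dense set of $1$-Lipschitz functions and subtracting the mean.

We have $|\varphi_t|\le1/2$, and the fibres of $(1+\varphi_s)\rho_s$ are $(a+2)$-regular probability densities. Comparing them with those of $\rho_s$ by (1) gives
$$\Big|\int(\varphi_s\circ G^s_\eta)(\varphi_t\circ G^t_\eta)\,d\kappa\Big|\le\theta^{|t-s|}.$$
So $\Psi=T^{-1}\sum_{t<T}\varphi_t\circ G^t_\eta$ satisfies $|\Psi|\le1/2$ and $\int\Psi^2d\kappa\le C/T$. For fixed $\lambda>0$, the entropy inequality gives
$$\lambda\int\Psi\,d\eta\le H(\eta|\kappa)+\log\int e^{\lambda\Psi}d\kappa\le M+a+o(1).$$
The average in the lemma is at most $\int\Psi\,d\eta+1/T$. Let $T\to\infty$, then $\lambda\to\infty$. ∎

**Lemma 7.** *Fix $M,\varepsilon>0$.*

*(a) There are $T,\delta>0$ such that, if $\kappa\in\mathcal R$, $H(\eta)\le M$ and $d(\eta,\kappa)<\delta$, then some $s<T$ satisfies*
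$$\bar d(\eta_s,\kappa_s)<\varepsilon,\qquad H(\eta_s|\kappa_s)\le H(\eta|\kappa)+2a\varepsilon .$$

*(b) Let $K\subset\mathcal R$ be compact with $\mathcal FK\subset K$, and let $Z\subset\mathcal P$ be closed. Suppose that every orbit contained in $\mathcal R\cap Z$ has an accumulation point in $K$. Then there is $T$ such that*
$$H(\eta)+\sum_{t<T}d(\eta_t,Z)\le M\quad\Longrightarrow\quad\min_{t<T}\bar d(\eta_t,K)<\varepsilon .$$

*(c) If $J:\mathcal R\to\mathbb R$ is $\bar d$-continuous and $J\circ\mathcal F\le J$, then $J$ is constant on each limit set.*

*Proof.* (a) Put $\rho_s=(G^s_\eta)_*\kappa$. By Lemma 6, choose $T$ so that some $s<T$ has $\bar d(\eta_s,\rho_s)<\varepsilon/2$. By (2), choose $\delta$ so that $\bar d(\rho_s,\kappa_s)<\varepsilon/2$ for all $s<T$. This gives the first bound. For the second,
$$H(\eta_s|\kappa_s)=H(\eta_s|\rho_s)+\int\log\frac{\rho_s}{\kappa_s}\,d\eta_s\le H(\eta|\kappa)-H(\kappa_s|\rho_s)+2a\varepsilon .$$

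(b) Take $\delta$ from (a) for the entropy bound $M+a$. The open sets
$$U_n=\{\nu:\ d(\nu_t,K)<\delta\text{ or }d(\nu_t,Z)>1/n\text{ for some }t<n\}$$
increase and cover $\mathcal R$. So one of them contains a neighbourhood of $\mathcal R$.

By Lemma 6 and (5), the orbit of $\eta$ visits that neighbourhood with uniformly bounded gaps. Thus one of the two alternatives defining $U_n$ occurs in every time block of a certain fixed length. The second occurs at most $nM$ times before time $T$. For $T$ large, the first therefore occurs within a bounded time, and (a) finishes the proof.

(c) Let $\nu\in\mathcal R$, $t_n\to\infty$ and $\nu_{t_n}\to\kappa$. Fix $s$. Along any subsequence on which $\nu_{t_n-s}$ converges, its limit $\kappa'$ satisfies $\mathcal F^s\kappa'=\kappa$. Then (1) and (2) give $\bar d(\nu_{t_n},\kappa)\le\theta^s+o(1)$. Since $s$ is arbitrary, $\bar d(\nu_{t_n},\kappa)\to0$. So $J(\kappa)$ equals the limit of the monotone sequence $J(\nu_t)$. ∎

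Call an approach *sharp* if $\bar d(\eta_n,\kappa_n)\to0$. In an approach to $\nu\notin K$ we have $t_n\to\infty$, since $K$ is compact and invariant. If the entropies are bounded, apply Lemma 7(a) with $\varepsilon\to0$ slowly. This replaces $(\eta_n,\kappa_n)$ by a common iterate of order at most $t_n$, and yields a sharp approach of no greater cost. We call this *sharpening*. For $\nu\in K$, the constant approach is sharp and has cost $0$. Hence:

> **(S)** If $V_K(\nu)<\infty$, there is a sharp approach from $K$ to $\nu$ with $H(\eta_n|\kappa_n)\to V_K(\nu)$.

**Lemma 8.** *If some sequence of networks converges to $W$, then $V_K\le H+3a$ for every limit set $K$.*

*Proof.* Fix $\kappa\in K$, $n\ge1$ and $\nu$ of finite entropy. The probability measures $m_N\propto e^{-nNd(L,\kappa)}\mathrm{Leb}$ are $n$-regular. They have rate $H+n\,d(\cdot,\kappa)-c_n$, where $c_n\le H(\kappa)\le a$.

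For large $t$ the measures $F^t_*m_N$ are $a$-regular, so their rate at $\nu$ is at most $H(\nu)+a$. By (4), some $\eta$ with $\mathcal F^t\eta=\nu$ satisfies
$$H(\eta)+n\,d(\eta,\kappa)\le H(\nu)+2a.$$
As $n\to\infty$, these profiles form an approach of cost at most $H(\nu)+3a$. ∎

This proves the finiteness claims in Theorems 1 and 2, since profiles of finite entropy are dense.

## 5. Proof of Theorem 1

Let $I$ be the rate of $\mu_N$ along a subsequence. It suffices to show that $I$ is given by the stated formula. By invariance and (4),
$$I(\nu)=\min\{I(\eta):\mathcal F^t\eta=\nu\}\qquad\text{for all }t.\tag{8}$$
In particular $I\circ\mathcal F\le I$. By Lemmas 5 and 7(c), $I$ takes a constant value $\lambda_i$ on $K_i$. Put $K=\bigcup_iK_i$.

**Step 1: $I=\min_i(\lambda_i+V_{K_i})$.** For an approach from $K_i$ to $\nu$ as in (S), lower semicontinuity and (6) give
$$I(\nu)\le\liminf I(\mathcal F^{t_n}\eta_n)\le\lim I(\eta_n)=\lambda_i+V_{K_i}(\nu).$$

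Conversely, let $I(\nu)<\infty$ and $\varepsilon>0$. Take $T$ from Lemma 7(b), with $Z=\mathcal P$ and $M=I(\nu)+a$. By (8) there is $\eta$ with $\eta_T=\nu$ and $I(\eta)=I(\nu)$. So there are $s<T$, an index $i$ and $\kappa\in K_i$ with $\bar d(\eta_s,\kappa)<\varepsilon$. By (6),
$$I(\nu)=I(\eta_s)\ge\lambda_i+H(\eta_s|\kappa)-2a\varepsilon .$$
Let $\varepsilon\to0$ along a sequence on which $i$ is constant. This gives $I(\nu)\ge\lambda_i+V_{K_i}(\nu)$. In particular $\min_i\lambda_i=\min I=0$.

**Step 2: flux balance.** For a nonempty proper subset $S\subset\{1,\dots,m\}$, put
$$\phi_\lambda(S)=\min_{i\in S,\,j\notin S}(\lambda_i+V_{ij}).$$
We claim that
$$\phi_\lambda(S)=\phi_\lambda(S^c).\tag{9}$$

Write $K_S=\bigcup_{i\in S}K_i$. Let $U,U'$ be the open $\delta$-neighbourhoods of $K_S,K_{S^c}$, with $\delta$ so small that they are disjoint. Under $\mu_N$ the process $(L_t)$ is stationary.

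Say that a *crossing* from $U$ to $U'$ starts at time $s$ if $L_s\in U$ and the next visit to $U\cup U'$ exists and lies in $U'$. Let $p_N$ be its probability, and let $p_N'$ be that of a crossing in the other direction. The two kinds alternate along every trajectory, so their numbers in $[0,n)$ differ by at most one. Taking expectations and letting $n\to\infty$ gives $p_N=p'_N$.

Let $i\in S$ and $j\notin S$. By (S) and (6), there are $\eta\in U$ and $t$ with $\eta_t\in U'$ and $I(\eta)$ arbitrarily close to $\lambda_i+V_{ij}$. Since $\mu_N(L_0\in U,\,L_t\in U')\le tp_N$, the large deviation lower bound and (3) give
$$\liminf N^{-1}\log p_N\ge-\phi_\lambda(S).$$

On the other hand,
$$p'_N\le\mu_N(L_1,\dots,L_T\notin U\cup U')+\sum_{t\le T}\mu_N(L_0\in U',\,L_t\in U).$$
Choose $T$ by Lemma 7(b), with $Z=\mathcal P$, $M=\phi_\lambda(S)+a+1$ and $\varepsilon=\delta/2$. By stationarity, (3) and $I\ge H-a$, the first term is at most $e^{-N(\phi_\lambda(S)+1-o(1))}$. Applying the large deviation upper bound to the other terms, we find $\eta$ and $t$ with
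$$d(\eta,K_{S^c})\le\delta,\qquad d(\eta_t,K_S)\le2\delta,\qquad I(\eta)\le\phi_\lambda(S).$$

Let $\delta\to0$ and pass to a subsequence. We obtain an approach of bounded entropy from some $K_j$, $j\notin S$, to a point of some $K_i$, $i\in S$. Sharpening does not increase $I(\eta_n)$. So (6) gives
$$\phi_\lambda(S)\ge\lambda_j+V_{ji}\ge\phi_\lambda(S^c).$$
Exchanging $S$ and $S^c$ proves (9).

**Step 3: $\lambda=\ell$.** Consider the Markov chain on $\{1,\dots,m\}$ with jump rates $e^{-NV_{ij}}$. By the Markov chain tree theorem [FW, Ch. 6, §3], its stationary weights are $e^{-N\ell_i+O(1)}$. Its stationary fluxes across each cut balance, so $\ell$ also satisfies (9).

It remains to show that (9) determines its solution up to a constant, as in max-balancing [SS]. Let $c=\max_i(\lambda_i-\ell_i)$, and let $S$ be the set of maximizers. If $S$ were proper, then
$$\phi_\lambda(S)=\phi_\ell(S)+c=\phi_\ell(S^c)+c>\phi_\lambda(S^c),$$
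contradicting (9). So $\lambda-\ell$ is constant. Both vectors have minimum $0$, so $\lambda=\ell$. ∎

## 6. Proof of Theorem 3

(a) Choose $T_1$ so that $\mathcal F^{T_1}\mathcal R$ lies within $\varepsilon/2$ of $\Lambda$. By Lemma 4, if $\gamma$ and $\delta$ are small, then $d(L_{t-T_1},\mathcal R)<\gamma$ implies $d(L_t,\Lambda)<\varepsilon$. By Lemma 2, the law of $F^{t-T_1}x$ is $a$-regular for $t\ge T$, if $T$ is large. Apply Lemma 3.

(b) Uniform attraction, invariance and continuity give $r<\min(r_0,\varepsilon)/2$ such that every point of $\mathcal R$ within $2r$ of $\mathcal A$ stays within $\varepsilon/2$ of $\mathcal A$ forever. Choose $T_1\ge1$ so that $\mathcal F^{T_1}$ takes all these points within $r/2$ of $\mathcal A$. Put $O=\{d(\cdot,\mathcal A)<r\}$.

By Lemma 4 there is $\gamma\in(0,r)$ such that, when $\|W_w-W\|_\square<\gamma$,
$$L_t\in O,\ \ d(L_t,\mathcal R)<\gamma\quad\Longrightarrow\quad L_{t+T_1}\in O,\ \ \max_{s\le T_1}d(L_{t+s},\mathcal A)<\varepsilon .\tag{10}$$

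Choose $T$ so that $\nu_T\in O$ and the laws at all times $t\ge T$ are $a$-regular. Then choose $\delta<\gamma$ so that $d(L_0,\nu)<\delta$ forces $L_T\in O$. By Lemma 3, $\mathbb P(d(L_t,\mathcal R)\ge\gamma)\le Ce^{-c_1N}$ for all $t\ge T$, with some $c_1>0$. A union bound and (10) prove (b) with $c=c_1/3$.

(c) By stationarity, (10) and Lemma 3, for every $n$,
$$\mu_N(L_0\notin O,\ L_{nT_1}\in O)=\mu_N(L_0\in O,\ L_{nT_1}\notin O)\le nCe^{-c_1N}.\tag{11}$$
So every subsequential rate $I$ of $\mu_N$ is at least $c_1$ at each point of the basin outside $\overline O$.

Let $\kappa$ be a boundary point of the basin. Its orbit stays at distance more than $2r$ from $\mathcal A$. Apply Lemma 7(a) to a point $\eta$ of the basin close to $\kappa$. For any $\varepsilon'\in(0,r)$ we get $s$ with $\bar d(\eta_s,\kappa_s)<\varepsilon'$, so $\eta_s\notin\overline O$. Since $I$ is $4a$-Lipschitz on $(\mathcal R,\bar d)$ and $I\circ\mathcal F\le I$,
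$$c_1\le I(\eta_s)\le I(\kappa_s)+4a\varepsilon'\le I(\kappa)+4a\varepsilon'.$$
Thus $I(\kappa)\ge c_1$. If no neighbourhood of $\kappa$ had exponentially small mass, a diagonal subsequence would have a rate vanishing at $\kappa$. This is a contradiction. ∎

## 7. Proof of Theorem 2

Conditioning on $\{\tau>t\}$ would destroy regularity, so we penalize leaving $O$ instead. Put
$$Qm=F_*\big(e^{-Nd(L,O)}m\big).$$
The function $x\mapsto Nd(L(x),O)$ is $1$-Lipschitz for the $\ell^1$ distance. Let $m_N$ be the initial law. By Lemma 2, every $Q^tm_N$ is $b'$-regular, where $b'=C_0b+a_0$.

The weight equals $1$ while $L\in O$. Writing $|m|$ for total mass, we therefore have
$$\mathbb P(\tau=t)\le(Q^tm_N)(L\notin O),\qquad\mathbb P(\tau\ge t)\le|Q^tm_N|.\tag{12}$$
By (3) and the assumption on $L_0$, $\mathbb P(\tau<T)\to0$ for each fixed $T$.

**Lower bound.** We may assume $V^->\varepsilon$. Put $v=V^--\varepsilon/2$. Since $\mathcal P\setminus O$ is compact, the definition of $V_K$ gives $\delta>0$ such that
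$$H(\eta|\kappa)>v+\varepsilon/4$$
whenever $\kappa\in K$, $d(\eta,\kappa)<\delta$ and the orbit of $\eta$ leaves $O$. Decrease $\delta$ so that $(a+b')\delta<\varepsilon/4$. Take $T$ from Lemma 7(b), with $Z=\overline O$, $M=v+b'$ and accuracy $\delta$.

We claim that $\sup_{t\ge T}\mathbb P(\tau=t)\le e^{-Nv}$ for large $N$. Suppose that this fails at times $t_N\ge T$ along a subsequence.

The measures $Q^{t_N-T}m_N$ then have mass in $[e^{-Nv},1]$. Along a further subsequence they have a rate $I_0$, equal to the rate of their normalizations plus a nonnegative constant. Define $I_s$ by (4), with $k_0=d(\cdot,O)$. Each $I_s$ with $s\le T$ has the same form. So it is nonnegative, is at least $H-b'$, and satisfies (6) with $b'$ in place of $b$.

By (12) and (4), there is $\eta$ with $\eta_T\notin O$ and
$$I_0(\eta)+\sum_{s<T}d(\eta_s,O)\le v .$$
Lemma 7(b) gives $s<T$ and $\kappa\in K$ with $\bar d(\eta_s,\kappa)<\delta$. Then
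$$v\ge I_s(\eta_s)\ge I_s(\kappa)+H(\eta_s|\kappa)-(a+b')\delta>v,$$
a contradiction. This proves the claim, and hence
$$\mathbb P\big(\tau\le e^{N(V^--\varepsilon)}\big)\le\mathbb P(\tau<T)+e^{-N\varepsilon/2}\to0 .$$

**Upper bound.** Put $v=V^++\varepsilon/2$. We claim that there is $T$ such that, for all large $N$ and every $b'$-regular probability measure $m$ on $\mathbb T^N$,
$$|Q^Tm|\le1-e^{-Nv}.\tag{13}$$
Otherwise there are $N_n\to\infty$ and $b'$-regular probability measures $m^n$ with $|Q^nm^n|>1-e^{-N_nv}$. Pass to a subsequence along which $m^n$ has a rate $I$.

Every $\eta$ with $I(\eta)<v$ has its whole orbit in $\overline O$. Indeed, if $\eta_s\notin\overline O$, then by (3) the mass lost in the first $s+1$ steps is at least $\frac12e^{-N_n(I(\eta)+o(1))}$. This contradicts the choice of $m^n$.

Let $I_t$ be the rate of $F^t_*m^n$, and put $J=\inf_tI_t\ge0$. By (4), $J\circ\mathcal F\le J$, and
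$$J(\eta)<v\quad\Longrightarrow\quad\text{the orbit of }\eta\text{ stays in }\overline O.\tag{14}$$
By Lemmas 2 and 5, all the $I_t$ satisfy (6) with a common constant, and therefore so does $J$. By Lemma 7(c), $J$ is constant on $K$.

Take a zero of $I$. Its orbit stays in $\overline O$, and $J$ vanishes along it. By Lemma 7(b), this orbit comes arbitrarily $\bar d$-close to $K$. So (6) shows that $J=0$ on $K$.

Now choose $\nu\notin\overline O$ with $V_K(\nu)<v$, and an approach to $\nu$ as in (S). By (6), $J(\eta_n)\to V_K(\nu)<v$. But $\mathcal F^{t_n}\eta_n\notin\overline O$ for large $n$. This contradicts (14), so (13) holds.

Applying (13) to the normalizations of $Q^{jT}m_N$ gives $\mathbb P(\tau\ge jT)\le(1-e^{-Nv})^j$. This proves the upper bound.

**Attractors.** Let $K$ be an attractor and $O=\{d(\cdot,K)<r\}$. The hypotheses hold for small $r$. For $r<r'$ we have
$$V^-(r)\le V^+(r)\le V^-(r').$$
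So $V^-=V^+$ at every continuity point of the monotone function $V^-$.

Fix $\kappa\in K$. Start from the product law whose $i$-th factor is the average of $\kappa_z$ over $((i-1)/N,i/N]$. This law is $a$-regular, and $L_0\to\kappa$ in probability. Theorem 3(b) and the upper bound give $V^+(r/2)>0$. Hence $V^-(r)>0$. ∎

## 8. Proof of Theorem 4

Let $X=[-\frac12,\frac12]$, $0<A\le0.4$ and $6<B\le18$. Put
$$f_r(x)=\frac{(r+4)x+r+1}{2rx+2},\qquad\Gamma(s)=A\tanh(Bs/A),\qquad r(x)=\Gamma(\bar x),$$
where $\bar x$ is the mean of $x\in X^N$. Each $f_r$ maps $X$ increasingly onto $[-\frac12,\frac32]$. The model of [BKZ] is $F=\Phi\bmod1$, with values in $X^N$, where $\Phi(x)_i=f_{r(x)}(x_i)$.

In this section $L(x)$ is the ordinary empirical measure and $d$ is the Wasserstein distance on $X$. The STO $\mathcal F$ satisfies $L\circ F=\mathcal F\circ L$. The model is discontinuous, so Theorem 3 does not apply directly. We use the following known facts.

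1. $F$ has a unique absolutely continuous invariant probability measure $\mu_N$ [BKZ, Thm 1].
2. $\mathcal F$ has three fixed densities $u_-$, $u_0=1$ and $u_+$. The densities $u_\pm$ are Lyapunov stable in $L^1$ and have $L^1$-open basins [BKZ, Thm 2; K2, Thm B].
3. Every limit point of $L_*\mu_N$ is carried by $\{u_-,u_0,u_+\}$ [BKZ, Thm 3].
4. $\mathcal F$ is weakly continuous at every absolutely continuous measure [K2, Lemma 2].
5. The basin of $u_+$ contains densities of arbitrarily small entropy $H$ [K2, Prop. 3, with $u=\tilde u=1$].

**Step 1: $\mu_N$ is regular, uniformly in $N$.** We have $\partial_rf_r/f_r'=(1-4x^2)/(4-r^2)\ge0$. For $\xi\in[-\frac12,\frac32]^N$, the equation
$$r=\Gamma\Big(\frac1N\sum_if_r^{-1}(\xi_i)\Big)$$
therefore has a nonincreasing right side, and exactly one solution in $[-A,A]$. So $\Phi$ is a bijection onto $[-\frac12,\frac32]^N$. The map $F$ has $2^N$ inverse branches, each defined on the whole cube.

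Expansion of $\Phi$ goes back to [BKZ]; we check that it is uniform in $N$. We have
$$D\Phi=\operatorname{diag}(f_r'(x_i))\,\big(\mathrm{Id}+y\mathbf 1^{\mathsf T}/N\big),\qquad y_i=\Gamma'(\bar x)\,\frac{1-4x_i^2}{4-r^2},$$
with
$$0\le y_i\le Y:=\frac{18(1-r^2/0.16)}{4-r^2},\qquad\frac1{f_r'}\le\lambda:=\frac{2+|r|}{2(2-|r|)}\le\frac34 .$$
Let $\bar y$ and $\varsigma^2\le\bar y(Y-\bar y)$ be the mean and variance of the $y_i$, and put $\alpha=1/(1+\bar y)$. In a suitable orthonormal basis,
$$(\mathrm{Id}+y\mathbf 1^{\mathsf T}/N)^{-1}=\begin{pmatrix}\alpha&0\\-\alpha\varsigma&1\end{pmatrix}\oplus\mathrm{Id}.$$
Its squared Euclidean norm $\beta\ge1$ satisfies $(\beta-1)(\beta-\alpha^2)=\alpha^2\varsigma^2\beta$. If $\bar y=0$, then $\beta=1$. Otherwise
$$\beta\le1+\frac{\alpha^2\varsigma^2}{1-\alpha^2}\le1+\frac Y2,\qquad\beta\le1+\alpha^2+\alpha^2\varsigma^2\le2\alpha+Y\alpha(1-\alpha).$$
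Use the second bound, maximized over $\alpha$, in the first two rows below. Use the first bound in the last row.

| range of $\lvert r\rvert$ | $Y\le$ | $\beta\le$ | $\lambda^2\le$ |
|---|---|---|---|
| $[0,\,0.26]$ | $4.5$ | $2.35$ | $0.422$ |
| $[0.26,\,0.33]$ | $2.65$ | $2.04$ | $0.487$ |
| $[0.33,\,0.4]$ | $1.48$ | $1.74$ | $0.563$ |

In each case $\|D\Phi^{-1}\|_2^2\le\beta\lambda^2<0.995$.

The matrix $D\Phi$ is the sum of an expanding diagonal matrix and a matrix with entries $O(1/N)$. So the identity in the proof of Lemma 1(ii) gives (E2). Moreover,
$$\log\det D\Phi=\sum_i\log f'_r(x_i)+\log(1+\bar y)$$
has partial derivatives bounded uniformly in $N$, since $\partial_jr=O(1/N)$. All inverse branches are defined on the convex set $X^N$, so the estimate on branches in Lemma 2 applies. Thus $\mu_N$ is $a$-regular on $X^N$ for some $a$ independent of $N$.

**Step 2: the flux into the stable phase is exponentially small.** Let $\mathcal R$ be the set of $a$-regular probability densities on $X$. Enlarge $a$ so that $\mathcal F\mathcal R\subset\mathcal R$ and $u_+\in\mathcal R$. Lemma 3 holds on $X^N$, with martingale differences bounded by $1$. The weak and $L^1$ topologies agree on $\mathcal R$, by the Arzelà–Ascoli theorem.

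Choose an open ball $O$ about $u_+$ such that $u_0\notin\overline O$ and $\overline O\cap\mathcal R$ lies in the basin of $u_+$. By compactness and Lyapunov stability, $\mathcal F^{T_1}(\overline O\cap\mathcal R)\subset O$ for some $T_1\ge1$.

By fact 4 and compactness, there is $\gamma>0$ such that $\eta\in O$ and $d(\eta,\mathcal R)<\gamma$ imply $\mathcal F^{T_1}\eta\in O$. Hence (11) holds, with $c_1>0$ independent of $n$.

**Step 3: the unstable phase has exponentially small mass.** Choose $\varepsilon<c_1/(2a+2)$ so small that the open $\varepsilon$-ball $U_0$ about $u_0$ misses $O$. The density of $\mu_N$ is symmetric under permutations, by uniqueness. Also
$$N\,d(L(x),L(x'))=\min_\pi|\pi x-x'|_1,$$
where $\pi$ runs over coordinate permutations. So on $\{L\in U_0\}$ the density varies by a factor of at most $e^{2a\varepsilon N}$.

By fact 5 and Pinsker's inequality, the basin of $u_+$ contains some $v\in U_0$ with $H(v)<\varepsilon$. By fact 4, there are $n$ and an open set $U$ with $v\in U\subset U_0$ and $\mathcal F^{nT_1}U\subset O$. Sanov's theorem gives $\mathrm{Leb}(L\in U)\ge e^{-\varepsilon N}$ for large $N$. Using (11),
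$$\mu_N(L\in U_0)\le e^{2a\varepsilon N}\,\frac{\mu_N(L\in U)}{\mathrm{Leb}(L\in U)}\le nC\,e^{-(c_1-(2a+1)\varepsilon)N}.$$
This is exponentially small. By fact 3, every limit point of $L_*\mu_N$ is carried by $\{u_-,u_+\}$. The symmetry $x\mapsto-x$ preserves $\mu_N$ and exchanges $u_\pm$, so both weights equal $\frac12$. ∎

## 9. An attractor that the SRB measure ignores

This analytic example on Erdős–Rényi graphs shows that stability under the STO does not determine the long-time statistics of the network.

Let $\zeta$ be the inverse of the circle diffeomorphism $x\mapsto x+\frac1{4\pi}\sin2\pi x$. Put
$$f(x)=\zeta(11x),\qquad h(x,y)=\frac1{2\pi}\Big(\frac1{20}+6\sin2\pi y\Big).$$
Then $\min f'-\|\partial_1h\|_\infty-\|\partial_2h\|_\infty=22/3-6>1$. Let $w$ be the adjacency matrix of the random graph $G(N,s)$, divided by $N$. These networks converge almost surely to $W\equiv s$.

**Proposition.** *For an open interval of $s$, Theorem 1 applies with three fixed points, two of which are attractors, and $I$ is strictly positive at one of the attractors.*

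*Proof.* Let $\nu^u$ have density $1+\frac12\cos(2\pi x-u)$ on every fibre. The map $f$ pushes Lebesgue measure, and each of these densities, to $1+\frac12\cos2\pi x$. Hence
$$\mathcal F\nu^u=\nu^{\psi_s(u)},\qquad\psi_s(u)=s\Big(\frac1{20}+\frac32\sin u\Big).$$
For $\nu\in\mathcal R$ and $t\ge1$, the profile $(G^t_\nu)_*\mathrm{Leb}$ has the form $\nu^{u(t)}$, with $u(t)$ continuous in $\nu$. By (1), uniformly in $\nu$,
$$d(\mathcal F^t\nu,\nu^{u(t)})=O(\theta^t),\qquad u(t+1)=\psi_s(u(t))+O(\theta^t).$$
So every limit set lies in the circle $\{\nu^u\}$, and each fixed point with $|\psi_s'|<1$ gives an attractor.

The map $\psi_s$ takes values in $(-\frac\pi2,\frac\pi2)$ and is increasing there. So all its orbits converge to fixed points. By concavity it has exactly one positive fixed point $u_+(s)$, which is attracting.

By convexity on $(-\frac\pi2,0)$, there is $s_0\in(0,1)$ such that for $s>s_0$ it has exactly two negative fixed points $u_-<u_0$. The point $u_-$ is attracting, and $u_0-u_-\to0$ as $s\downarrow s_0$. So Theorem 1 applies for $s>s_0$.

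Carry out the construction in the proof of Theorem 3(b) for $W\equiv s_0$ and $\mathcal A=\{\nu^{u_+(s_0)}\}$. Take $O$ so small that $\overline O$ contains no $\nu^u$ with $u\in[-\frac\pi2,0]$. Estimate (11) requires only $\|W_w-s_0\|_\square<\gamma$. So it holds for all $s$ near $s_0$, with the same $c_1$.

For $u\in(u_0,0)$, the orbit of $\nu^u$ converges to $\nu^{u_+(s)}\in O$. Therefore $I(\nu^u)\ge c_1$. Since $I$ is $4a$-Lipschitz on $(\mathcal R,\bar d)$,
$$I(\nu^{u_-})\ge c_1-\frac{4a}{2\pi}(u_0-u_-),$$
which is positive for $s>s_0$ close to $s_0$. ∎

A network started from the product law of $\nu^{u_-}$ thus stays near that state for an exponentially long time, with probability tending to one. Yet Lebesgue-almost every orbit spends only an exponentially small fraction of all time there.
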